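# Asymptotics and terminal velocities for vortices of the Ginzburg–Landau wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ginzburg–Landau wave equation in two space dimensions, for data containing $n$ receding vortices of degree one. We first show, with no symmetry assumption, that if the energy on one late hyperboloid is nearly the least that the vortex positions allow, then this remains true for all later times. We then derive the asymptotic behavior. Inside the light cone the solution converges to a homogeneous function. The velocities follow a gradient flow in the time $\log\log t$ and converge to a critical point of an explicit renormalized energy. In particular, terminal velocities cannot be prescribed: two vortices with any distinct initial velocities end up back to back, each with Lorentz factor $1+1/\sqrt2$.

## 1. Introduction

### 1.1. The equation

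We consider the equation
$$\partial_t^2u-\Delta_xu+(|u|^2-1)u=0,\qquad u:\mathbb R^{1+2}\to\mathbb C.\tag{1.1}$$
This is the Goldstone model, whose vortices describe parallel global strings. Near $|u|=1$ it is a wave-Klein-Gordon system, with a massless phase and a massive modulus.

Identify $\mathbb R^2$ with $\mathbb C$. For $n\ge1$ there is a static solution $U_n=f_n(|x|)(x/|x|)^n$, with $f_n=1+O(|x|^{-2})$ and $f_n'=O(|x|^{-3})$ [HH]. Its energy diverges logarithmically, and vortices of the same sign repel with a force inversely proportional to their distance. We ask what this force does to them as $t\to\infty$.

We call a smooth solution *admissible* if, for some $t_0>0$, the pair $(u-U_n,\partial_tu)(t_0)$ has compact support in $\{|x|<t_0\}$. After a time translation, this includes every smooth compactly supported perturbation of $U_n$, of any size. Velocities are measured in the rest frame of $U_n$.

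Inside the light cone we write
$$(t,x)=\rho\Big(\frac{1+|y|^2}{1-|y|^2},\frac{2y}{1-|y|^2}\Big),\qquad \rho=e^s,\qquad y\in\mathbb D=\{|y|<1\}.$$
The point $y$ represents the velocity $2y/(1+|y|^2)$, with Lorentz factor $\Gamma(y)=\frac{1+|y|^2}{1-|y|^2}$. Let $\mathbb H$ be $\mathbb D$ with the hyperbolic metric $g=\lambda^2|dy|^2$, where $\lambda=2/(1-|y|^2)$. An admissible solution has finite hyperboloidal energy
$$E(s)=\int_{\mathbb H}\tfrac12|u_s|^2+\tfrac12|\nabla u|^2+\tfrac14e^{2s}(|u|^2-1)^2 .$$

Let $\mathcal M$ be the set of $n$-tuples of distinct points of $\mathbb H$. For $b\in\mathcal M$ put
$$\Phi_b(y)=\prod_{l=1}^n(y-b_l)(1-\bar b_ly),\qquad u_b=\Phi_b/|\Phi_b|,$$
$$W(b)=-\pi\sum_{l\ne m}\log|b_l-b_m|-\pi\sum_{l,m}\log|1-b_l\bar b_m|+\pi\sum_l\log\lambda(b_l).\tag{1.2}$$
The function $W$ is real analytic on $\mathcal M$ and has compact sublevel sets. We set $W=+\infty$ outside $\mathcal M$.

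We define the *vortex positions* $a(s)$ through the moments of the vorticity:
$$\sum_{l=1}^na_l(s)^k=\frac1\pi\int_{\mathbb D}y^k\det(\partial_yu)\,dy,\qquad 1\le k\le n.\tag{1.3}$$
They depend continuously on $s$, and we label them continuously while they are distinct. The *excess energy* is
$$\mathcal E(s)=E(s)-n(\pi s+\gamma)-W(a(s)),$$
where $\gamma$ is the core constant of [BBH], recalled in Section 3. Lemma 3.1 shows that when $W(a)$ and $\mathcal E$ are bounded as below, the vorticity is within $O(e^{-cs})$ of $\pi\sum\delta_{a_l}$ and $\mathcal E\ge-o(1)$.

**Theorem 1.1 (Asymptotic behavior).** *Let $n\ge1$, $K\in\mathbb R$ and $\delta>0$. There are $\delta_0>0$ and $s_*$ with the following property. Suppose $u$ is admissible and, for some $s_0\ge s_*$,*
$$W(a(s_0))\le K,\qquad \mathcal E(s_0)\le\delta_0.\tag{1.4}$$

1. *For all $s\ge s_0$ we have $\mathcal E(s)\le\delta$ and $W(a(s))\le W(a(s_0))+\delta$.*
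2. *There is a smooth curve $b(s)\in\mathcal M$ with $\operatorname{dist}(a_l,b_l)\le1/s$ such that, with the hyperbolic gradient,*
$$\int_{s_0}^\infty\big|\pi s\,b'(s)+\nabla W(b(s))\big|\,\frac{ds}s\le\delta .$$
3. *As $s\to\infty$, $a(s)$ converges to a critical point $a^\infty$ of $W$, and $\|u(s,\cdot)-u_{a^\infty}\|_{L^2(\mathbb H)}\to0$.*

Since $K$ is arbitrary, the initial velocities need not be small, or close to the final ones.

**Proposition 1.2.** *Let $b\in\mathcal M$, $K>W(b)$ and $\delta_0>0$. For every large $s_0$ there is an admissible solution satisfying (1.4) with strict inequalities, and $a(s_0)\to b$ as $s_0\to\infty$. These inequalities persist under smooth perturbations of the data at $t=t_0$ that are small in $H^1\times L^2$ and supported in a fixed compact subset of $\{|x|<t_0\}$.*

**Theorem 1.3 (Terminal velocities).** *The limit in Theorem 1.1 satisfies*
$$\sum_l\Gamma(a^\infty_l)+2\sum_{k\ge1}\Big|\sum_l(a_l^\infty)^k\Big|^2=n^2.\tag{1.5}$$
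*If $n=1$, the terminal velocity is zero. If $n=2$, the terminal velocities are opposite and*
$$\Gamma=1+\frac1{\sqrt2},\qquad\text{so that the speed is }\sqrt{4\sqrt2-5}\approx0.81 .$$
*Moreover, if any admissible solution has $\mathcal E(s_k)\to0$ and $a(s_k)\to a^*\in\mathcal M$ along a sequence $s_k\to\infty$, then $a^*$ lies in the critical set of $W$, which has measure zero.*

We do not prove that the excess energy tends to zero. We also do not treat vortices of opposite signs, or vortices released from rest.

The formal theory of vortex motion goes back to Neu [N]. Rigorous motion laws for (1.1) were obtained by Lin [Li] and Jerrard [J1]. In our units, they follow vortices at distance $L\to\infty$ for times of order $L\sqrt{\log L}$, at speeds tending to zero. Jerrard [J2] treated relativistic defects in higher dimensions on finite rescaled time intervals. Slow motion in the gauged model was studied in [St, GS].

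For a single vortex, Palacios–Pusateri [PP] proved decay for the co-rotational linearization of (1.1), and they discuss the open nonlinear problem. Orbital stability under the Gross–Pitaevskii flow is proved in [GPS], and asymptotic stability in the gauged model is the subject of [LPPSS]. To our knowledge, Theorem 1.1 is the first description of interacting vortices of (1.1) up to $t=\infty$. Theorem 1.3 contrasts with the multi-solitons of [CM, MM2], whose velocities are free parameters.

### 1.2. Heuristics for the asymptotics

With $\varepsilon=e^{-s}$, equation (1.1) becomes a damped wave equation on $\mathbb H$:
$$u_{ss}+u_s-\Delta u+\varepsilon^{-2}(|u|^2-1)u=0.\tag{1.6}$$
Here a vortex with constant velocity is at rest, and its core shrinks like $\varepsilon$.

We describe the massless field in the interior by a homogeneous function solving an elliptic problem on the hyperboloid, as is done for wave-Klein-Gordon systems in [CL]. In our case the phase is harmonic on $\mathbb H$ and winds around the vortices. Matching with $U_n$ across the light cone gives the boundary value $y^n$. The solution is $u_b$, the canonical harmonic map of [BBH], and $W$ is its renormalized energy.

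Each vortex has mass $\pi s$, so we expect $(\pi sb')'+\pi sb'=-\nabla W$. The friction dominates, which gives a gradient flow in $\log s$.

Identity (1.5) can be read as conservation of energy at order $\log t$. Of the initial energy $\pi n^2\log t$ in $\{|x|\lesssim t\}$, the vortices retain $\pi\sum\Gamma(a_l^\infty)\log t$, and the rest is radiated near the light cone.

### 1.3. Energy estimates

The derivative of $E$ contains the pressure in the cores, which we cannot control. We therefore use a multiplier that agrees to high order with a constant vector field at each vortex. Related multipliers appear in [J2, MM1].

The resulting bulk term is a positive quadratic form plus a multiple of the Lagrangian. We remove the massless part of the Lagrangian by conservation of charge, and the massive part by a normal form in the spirit of [Sh]. The lower order terms are handled by a weak norm estimate for the phase. No decay of the massive field is needed.

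One error of size $(|\nabla W|+s|b'|)/s$ remains. It is integrable by the Łojasiewicz inequality, which we use for a perturbed gradient flow as in [HT].

## 2. Notations

### 2.1. Hyperboloidal coordinates

Unless indicated otherwise, integrals, derivatives, distances and discs $D(b,\tau)$ refer to $\mathbb H$. We write $z_1\cdot z_2=\operatorname{Re}(\bar z_1z_2)$ and $z_1\times z_2=\operatorname{Im}(\bar z_1z_2)$. The gradient rotated by $\pi/2$ is $\nabla^\perp$. The notation $\frac d{ds}O(X)$ means the derivative of a function of size $O(X)$.

The spaces $H^k$ are defined by powers of $1-\Delta$. Recall that on $\mathbb H$ we have $-\Delta\ge\frac14$, $H^2\subset L^\infty$ and $H^3\subset W^{1,\infty}$.

By finite speed of propagation, an admissible solution equals $U_n$ outside a compact subset of $\mathbb H$, locally uniformly in $s$. Hence $u(s,\cdot)$ is Lipschitz on $\overline{\mathbb D}$ and, like $u_b$, equals $y^n$ on $\partial\mathbb D$. Near $\partial\mathbb D$, the quantities $u-u_b$, $u_s$ and $|\nabla u|$ are $O(1-|y|)$. They are therefore square integrable there, and the quadratic fluxes below vanish at infinity.

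### 2.2. Conservation laws

Put
$$w=\tfrac12(|u|^2-1),\qquad V=\varepsilon^{-2}w^2,\qquad e=\tfrac12|u_s|^2+\tfrac12|\nabla u|^2+V,$$
$$p=u_s\cdot\nabla u,\qquad q=u\times u_s,\qquad j=u\times\nabla u,$$
$$T=\nabla u\otimes\nabla u-\big(\tfrac12|\nabla u|^2-\tfrac12|u_s|^2+V\big)g .$$
Then $\operatorname{tr}T=|u_s|^2-2V$, and (1.6) gives
$$e_s=\operatorname{div}p-\operatorname{tr}T,\qquad p_s+p=\operatorname{div}T,\qquad q_s+q=\operatorname{div}j.\tag{2.1}$$
Thus, if $\phi(s,y)$ is smooth and constant outside a compact set in $y$,
$$\frac d{ds}\int(\phi e-\nabla\phi\cdot p)=-\int(\phi g-\nabla^2\phi):T+\int(\phi_se-\nabla\phi_s\cdot p).\tag{2.2}$$

### 2.3. The homogeneous solutions

Write locally $u_b=e^{i\Theta_b}$, and set
$$j_b=\nabla\Theta_b=\nabla^\perp\log|\Phi_b|,\qquad T_b=j_b\otimes j_b-\tfrac12|j_b|^2g .$$
Then $\operatorname{div}j_b=0$ in distributions. The tensor $T_b$ is trace free, and divergence free away from the points $b_l$.

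Let $d=\min_l\operatorname{dist}(y,b_l)$ and $\hat d=\min(d,1)$. The boundary value of $u_b$ does not depend on $b$, so on compact subsets of $\mathcal M$ the explicit formula gives
$$|j_b|+|\nabla_b\Theta_b|\lesssim\frac{1-|y|}{\hat d},\qquad|\nabla_bj_b|+|\nabla_b^2\Theta_b|\lesssim\frac{1-|y|}{\hat d^{\,2}}.\tag{2.3}$$

Near $b_l$ we have $\Theta_b=\theta_l+H_l$. Here $\theta_l=\arg\frac{y-b_l}{1-\bar b_ly}$ is the geodesic polar angle, and $H_l=\arg\Psi_l$ is smooth, with
$$\Psi_l=(1-\bar b_ly)^2\prod_{m\ne l}(y-b_m)(1-\bar b_my).$$
Differentiating (1.2), we find
$$\nabla_{b_l}W=-2\pi\nabla\log|\Psi_l|(b_l)=2\pi\nabla^\perp H_l(b_l).\tag{2.4}$$
We also note that $W(b)=\pi\sum_l\log\big(\lambda(b_l)/|\Phi_b'(b_l)|\big)$.

## 3. Estimates on a fixed hyperboloid

Let $E_\varepsilon(v)=\int_{\mathbb D}\frac12|\partial_yv|^2+\frac1{4\varepsilon^2}(|v|^2-1)^2\,dy$ be the Euclidean energy. By [BBH], the limit
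$$\gamma=\lim_{\varepsilon\to0}\Big(\min\{E_\varepsilon(v):v=y\text{ on }\partial\mathbb D\}-\pi|\log\varepsilon|\Big)$$
exists. We use two known results.

**(A)** *Suppose $v=y^n$ on $\partial\mathbb D$ and $E_\varepsilon(v)\le\pi n|\log\varepsilon|+C_0$. For $\varepsilon$ small depending on $n,C_0$, there are $a'_1,\dots,a'_n\in\overline{\mathbb D}$ such that*
$$\Big|\int_{\mathbb D}\phi\det(\partial_yv)\,dy-\pi\sum_l\phi(a_l')\Big|\le C\varepsilon^c\|\phi\|_{W^{1,\infty}(\mathbb D)}\tag{3.1}$$
*for all Lipschitz $\phi$, where $c,C>0$ depend only on $n,C_0$.*

This is the ball construction and Jacobian estimate of [SS, Theorems 4.1 and 6.1]. One extends $v$ by $(y/|y|)^n$ to $\{|y|<2\}$ and takes balls of total radius $\varepsilon^{1/(2n+2)}$. The lower bound forces their degrees to satisfy $\sum|d_i|\le n$, while $\sum d_i=n$.

**(B)** *If $\varepsilon_k\to0$ and $\det(\partial_yv_k)\to\pi\delta_0$ in the norm dual to Lipschitz functions vanishing on $\partial\mathbb D$, then $\liminf\,(E_{\varepsilon_k}(v_k)-\pi|\log\varepsilon_k|)\ge\gamma$.*

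Here $\delta_0$ is the Dirac mass. A quantitative form is in [JS]; see also [JSm, Appendix B].

The next lemma is a hyperbolic version of the coercivity of the excess energy from [CJ, JS]. Let $C_l$ be the component of $\{|\Phi_a|<s^{-4}\}$ containing $a_l$. Put $\Omega=\mathbb H\setminus\bigcup C_l$, $d_a=\min_l\operatorname{dist}(y,a_l)$, and
$$\mathfrak e=\tfrac12|u_s|^2+\mathbf 1_\Omega\big(\tfrac12|\nabla u-ij_au|^2+V\big).$$

**Lemma 3.1.** *Suppose $W(a(s))\le K+2$, $\mathcal E(s)\le1$, and $s$ is large. Then (3.1) holds for $u$ with $a'=a$. With constants depending only on $n,K$, and with $o(1)\to0$ as $s\to\infty$,*
$$\int\mathfrak e\le\mathcal E+o(1),\tag{3.2}$$
$$\int_{C_l}e=\pi s+O(\log s),\qquad\int_\Omega e\lesssim\log s,\qquad\int V+\min(d_a,1)\,e\lesssim1,\tag{3.3}$$
$$\int_{d_a<\tau}d_ae+|j|+|q|\lesssim\tau\qquad(s^{-2}\le\tau\le1),\tag{3.4}$$
$$\|j-j_a\|_{L^1+L^2}+\|q\|_{L^1+L^2}\lesssim\Big(\int\mathfrak e\Big)^{1/2}+s^{-3}.\tag{3.5}$$

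*Proof.* Since $\lambda\ge1$, we have $E_\varepsilon(u)\le E$, so (A) applies. By (1.3), the first $n$ power sums of $a$ and $a'$ differ by $O(\varepsilon^c)$. The $a_l$ are uniformly separated, so $|a-a'|\lesssim\varepsilon^c$ after relabeling. This proves the first claim.

On $\Omega$ we use
$$|\nabla u|^2=|\nabla u-ij_au|^2+|j_a|^2+2j_a\cdot(j-j_a)-2w|j_a|^2.$$
The last term has integral $o(1)$, since $\|w\|_2\lesssim\varepsilon\sqrt s$.

For the third term, $\mathbf 1_\Omega j_a=\nabla^\perp\phi$ with $\phi=\max(\log|\Phi_a|,-4\log s)$, whose Lipschitz norm is $O(s^4)$. The form $j-j_a$ has zero tangential part on $\partial\mathbb D$, and its curl is $2\det(\partial_yu)-2\pi\sum\delta_{a_l}$. So this term has integral $O(s^4\varepsilon^c)$.

On $\partial\mathbb D$, the function $\log|\Phi_a|$ has mean zero and constant normal derivative. Green's formula therefore gives $\frac12\int_\Omega|j_a|^2=4\pi n\log s$. Hence
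$$E=\int\mathfrak e+4\pi n\log s+\sum_l\int_{C_l}\big(\tfrac12|\nabla u|^2+V\big)+o(1).$$

The set $C_l$ contains a Euclidean disc about $a_l$ of radius $(1-o(1))s^{-4}/|\Phi_a'(a_l)|$. Rescaling this disc and using (3.1) and (B), we get
$$\int_{C_l}\tfrac12|\nabla u|^2+V\ge\pi\log\frac{\lambda(a_l)}{s^4|\Phi_a'(a_l)|\,\varepsilon}+\gamma-o(1).\tag{3.6}$$
Summing gives (3.2), and shows that (3.6) is an equality up to $O(1)$. Inequality (3.6) also holds with $2\varepsilon$ in place of $\varepsilon$. This lowers the left side by $\frac34\int_{C_l}V$ and the right side by $\pi\log2$, so $\int_{C_l}V\lesssim1$.

Finally, $|u|\le2+|w|$ and $\|w\|_2\lesssim\varepsilon$. On $\Omega$ we have
$$e\lesssim\mathfrak e+|j_a|^2,\qquad j-j_a=u\times(\nabla u-ij_au)+2wj_a .$$
On the cores, $\int_{C_l}d_ae+|j|+|j_a|\lesssim s^{-3}$. The remaining claims follow from these bounds, (2.3) and the Cauchy–Schwarz inequality. ∎

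## 4. The position of the vortices

We begin the proof of Theorem 1.1. We may assume that $\delta$ is small in terms of $n,K$. We then choose $R\le\delta$ small in terms of $\delta$, and finally choose $\delta_0$ and $1/s_*$ small.

Constants in $\lesssim$, $O$, $c$, $C$ depend only on $n,K$. A subscript $R$ allows dependence on $\delta$ and $R$ as well. From now on $o(1)$ tends to zero uniformly as $\delta_0+1/s_*\to0$.

### 4.1. The multiplier

Take $R$ so small that the discs $D(b_l,10R)$ are disjoint when $W(b)\le K+2$. Fix a smooth nonincreasing $\chi$ with $\chi(\tau)=1-\tau^8$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define
$$F(y,b)=1+\int_0^d\chi(\tau/R)\sinh\tau\,d\tau,\qquad B=Fg-\nabla^2F .$$
Both are smooth in $(y,b)$. An integration by parts shows that the angular and radial eigenvalues of $B$ are
$$B_1=\frac1R\int_0^d|\chi'(\tau/R)|\cosh\tau\,d\tau,\qquad B_2=B_1+\frac{\sinh d}R|\chi'(d/R)| .$$
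Hence, with absolute constants,
$$c\min(d/R,1)^8g\le B\le C\min(d/R,1)^8g.\tag{4.1}$$

We also put
$$\xi_l=-\nabla_{b_l}F,\qquad A_l=\nabla_{b_l}B=\nabla^2\xi_l-\xi_lg .$$
They vanish outside $D(b_l,R)$. In that disc $\xi_l=\chi(d/R)\sinh d\,(\cos\theta_l,\sin\theta_l)$. Thus $|\xi_l|\lesssim R$ and $|\nabla\xi_l|\lesssim1$. Since $B$ vanishes to eighth order at $b_l$, we have $|A_l|\lesssim_R\hat d^{\,7}$.

### 4.2. Bootstrap assumption

Define the modified energy and the momenta by
$$I(s,b)=\int Fe-\nabla F\cdot p,\qquad\mu_l=-\nabla_{b_l}I=\int\xi_le-\nabla\xi_l\cdot p .$$
Let $b(s)$ solve
$$\pi s\,b'=\mu,\qquad b(s_0)=a(s_0).\tag{4.2}$$
Vectors at $b_l(s)$ are written in a parallel orthonormal frame. We assume that on $[s_0,s_1]$
$$W(b)\le K+1,\qquad\operatorname{dist}(a_l,b_l)\le1/s,\qquad\mathcal E\le\delta.\tag{4.3}$$
Then Lemma 3.1 applies. Put
$$\eta=\Big(\int\mathfrak e(s_0)\Big)^{1/2}=o(1),\qquad\omega(s)=\frac1s+\eta e^{-(s-s_0)/4}.$$

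**Lemma 4.1.** *On $[s_0,s_1]$ we have*
$$\mu_l'+\mu_l=\int A_l:T+O_R(\omega^{1/2}),\tag{4.4}$$
$$|b'|\lesssim_R\min(\omega,s^{-1/2}),\qquad|b''|\lesssim_R1,\tag{4.5}$$
$$\operatorname{dist}(a_l,b_l)\lesssim R/s,\qquad|I-E|\lesssim R.\tag{4.6}$$

*Proof.* We have $\partial_s\xi_l=-\nabla_{b_l}^2F\,b_l'$, and $\nabla^2_{b_l}F=\mathrm{Id}+O_R(d)$ on $D(b_l,R)$. By (3.3) and (4.2),
$$\int e\,\partial_s\xi_l=-\mu_l+O_R(|b'|\log s).$$
Also $\int|p|\lesssim\sqrt s\,\|u_s\|_2$. So (2.2) gives
$$\mu_l'+\mu_l=\int A_l:T+O_R(s^{-1/2}|\mu|),$$
and the integral is $O_R(1)$ by (3.3) and (4.3).

Let $\nu_l=\int\xi_le$. By (3.4),
$$\nu_l=\xi_l(a_l)\int_{D(a_l,2R)}e+O(R).\tag{4.7}$$
In particular $|\nu(s_0)|\lesssim R$ and $|\mu(s_0)|\lesssim1+\eta\sqrt{s_0}$. Grönwall's inequality now gives
$$|\mu|\le C_R+C\eta\sqrt{s_0}\,e^{-(s-s_0)/2},$$
and (4.4) and (4.5) follow.

Next, $-\int\nabla\xi_l\cdot p=\mu_l-\nu_l$, so the first identity in (2.1) gives
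$$\nu_l'+\nu_l=-\int\xi_l\operatorname{tr}T+O_R(|b'|\log s)=O(R).$$
Thus $|\nu|\lesssim R$, and (4.7) and (3.3) give the first bound in (4.6).

For the second, use $0\le F-1\lesssim R\hat d$ and $|\nabla F|^2\lesssim Rd\,\mathbf 1_{d<R}$. By (3.3) and (3.4), these give $\int(F-1)e\lesssim R$ and $\int|\nabla F|^2|\nabla u|^2\lesssim R^2$. ∎

## 5. Estimates away from the vortices

### 5.1. Decomposition of the solution

Put
$$r=R^{1/2}/s,\qquad\Theta=\Theta_{b(s)},\qquad v=u\,\bar u_{b(s)} .$$
For small $R$ we have $\operatorname{dist}(a_l,b_l)\le r/10$. By (2.3), (4.5) and (4.6), on $\{d>r/2\}$ we have $\|j_a-j_b\|_2^2\lesssim R$ and $\|\Theta_s\|_2=o(1)$. Hence (3.2) gives
$$\int_{d>r/2}|v_s|^2+|\nabla v|^2+V\lesssim\delta.\tag{5.1}$$

For the massive field it is convenient to use physical units. Let $\tilde\nabla$, $\tilde\Delta$ and $dA$ refer to the metric $\rho^2g$, and let a dot denote $\partial_\rho=\varepsilon\partial_s$. The left side of (5.1) is then the integral of $|\dot v|^2+|\tilde\nabla v|^2+w^2$ against $dA$.

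We write $\mathcal R$ for any function whose $L^2(dA)$ norm on the region considered is at most $\varepsilon s^C$. Substituting $u=u_bv$ in (1.6) and using (2.3) and (4.5), we get
$$\ddot v-\tilde\Delta v+2wv=\mathcal R\qquad\text{on }\{d>r/2\}.\tag{5.2}$$

Let $S$ be averaging against a fixed smooth nonnegative radial bump of physical radius one, normalized so that $S1=1$. The operators $\dot S$ and $\ddot S$ annihilate constants and have kernels of size $O(\varepsilon)$. Put $h=v-Sv$. Let $G(y)$ be the $L^2(dA)$ norm of $\tilde\nabla v$ on the disc of physical radius two about $y$.

For $d\ge3r/4$, the Sobolev–Poincaré inequality and (5.1) give $G+\big||Sv|-1\big|\lesssim\sqrt\delta$ and
$$|\tilde\nabla Sv|+|S\tilde\Delta v|+\big|S(2wv)-(|Sv|^2-1)Sv\big|+\|h\|_{L^4(D(y,\varepsilon),dA)}\lesssim G(y).\tag{5.3}$$

Write
$$Sv=(1+\alpha)z,\qquad|z|=1,\qquad M=v-z=\alpha z+h .$$
The map $z$ has energy $O(\delta)$ on $\{r<d<2r\}$, so it has degree zero around each $b_l$. Thus $z=e^{i\varphi}$ on $\{d\ge r\}$, where $\varphi$ is smooth and tends to zero at infinity. On this set,
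$$\|(\alpha,\dot\alpha,\dot\varphi)\|_{L^\infty\cap L^2(dA)}\lesssim\sqrt\delta,\qquad|\tilde\nabla\alpha|+|\tilde\nabla\varphi|\lesssim G.\tag{5.4}$$

Fix a smooth cutoff $0\le\chi_1\le1$ that vanishes on $[0,1]$ and equals one on $[2,\infty)$. Define
$$Q_0=|\tilde\nabla v|^2+G^2+|h|^2+\delta^{-1}(\alpha^4+|h|^4),\qquad Q=Q_0+\dot\varphi^2+|\dot h|^2,$$
$$\beta=\chi_1(d/2r)\operatorname{tr}B,\qquad\mathcal D(s)=\int\beta Q\,dA .$$
The quantity $\mathcal D$ will be the dissipation. It omits $\alpha^2$ and $\dot\alpha^2$, which carry the rest energy of the massive field.

**Lemma 5.1.** *We have*
$$\int_{d>r}Q\,dA\lesssim\delta,\qquad\int_{d>r}\hat d^{\,8}Q\,dA\lesssim\mathcal D+r^8,\qquad\int\beta Q_0\,dA\lesssim\int B(\nabla v,\nabla v)+\varepsilon .$$

*Proof.* The first bound follows from (5.1), (5.3) and (5.4), and the second from (4.1).

On $\{d>r\}$, the weight in (4.1) varies by a bounded factor on discs of physical radius three. So (5.3) proves the third bound for all terms except $\alpha^4$. For that term let $\sigma=\chi_1(d/r)\min(d/R,1)^4$, so that $\beta\lesssim\sigma^2$. The $L^1$ Sobolev inequality holds for $\rho^2g$ with the Euclidean constant. With norms taken against $dA$, it gives
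$$\|\sigma\alpha^2\|_2\lesssim\|\tilde\nabla(\sigma\alpha^2)\|_1\lesssim\sqrt\delta\,\|\sigma G\|_2+C_R\varepsilon .$$
Squaring completes the proof. ∎

### 5.2. The Klein-Gordon field

Call a density on $\{d>r\}$ *negligible* if it has the form $\partial_\rho X_0+\widetilde{\operatorname{div}}X_1+X_2$, where the $L^1(dA)$ norms of $X_0,X_1$ are $O_R(1)$ and that of $X_2$ is at most $\varepsilon s^C$. We write $\equiv$ and $\preceq$ for equality and inequality up to negligible densities.

Suppose $\zeta$ is supported in $\{d\ge2r\}$ and $|\zeta|+|\zeta_s|+|\nabla\zeta|\lesssim_R1$. Each physical derivative of $\zeta$ or $dA$ gains a factor $\varepsilon$. So for negligible $X$,
$$\int\zeta X\,dA=\frac d{ds}O(\varepsilon^{1/4})+O(\varepsilon^{1/4}).\tag{5.5}$$

Put
$$\mathcal L=|\tilde\nabla v|^2-|\dot v|^2+2w^2,\qquad\mathcal N=\tilde\nabla\varphi\cdot(v\times\tilde\nabla v)-\dot\varphi\,(v\times\dot v).$$

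**Lemma 5.2.** *We have $|\mathcal N|\lesssim Q$ and*
$$\mathcal L\equiv\mathcal N-\alpha^3+O(\sqrt\delta\,Q),\tag{5.6}$$
$$-\alpha^3\preceq C\sqrt\delta\,Q,\tag{5.7}$$
$$Q\preceq CQ_0-4\mathcal N.\tag{5.8}$$

*Proof.* Multiply (5.2) by $M$ and use $2v\cdot M=|M|^2+2w$. This gives
$$\mathcal L\equiv\mathcal N_0-w|M|^2,\qquad\mathcal N_0=\tilde\nabla z\cdot\tilde\nabla v-\dot z\cdot\dot v .$$
Since $w=z\cdot M+\frac12|M|^2$,
$$w|M|^2=\alpha^3+O(\alpha^2|h|+|h|^3+\alpha^4+|h|^4)=\alpha^3+O(\sqrt\delta\,Q).$$
Next, $\dot v=\dot\alpha z+(1+\alpha)\dot\varphi\,iz+\dot h$. With the pointwise bounds in (5.4), this gives
$$\mathcal N-\mathcal N_0=\tilde\nabla\varphi\cdot(M\times\tilde\nabla v)-\dot\varphi\,(M\times\dot v)=O(\sqrt\delta\,Q),$$
$$\mathcal N_0=-(1+\alpha)\dot\varphi^2-\dot\varphi\,(z\times\dot h)+O(Q_0).\tag{5.9}$$
This proves (5.6) and $|\mathcal N|\lesssim Q$.

Applying $S$ to (5.2) and using (5.3), we find
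$$\partial_\rho^2(Sv)=-(|Sv|^2-1)Sv+O(G)+\mathcal R.\tag{5.10}$$
The component along $z$ reads
$$\ddot\alpha+2\alpha=N,\qquad|N|\lesssim\alpha^2+\dot\varphi^2+G+|\mathcal R|,$$
so $N^2\preceq CQ$. The normal form consists of the two identities
$$\partial_\rho(\alpha\dot\alpha^3)=\dot\alpha^4+3\alpha\dot\alpha^2(N-2\alpha),\qquad\partial_\rho\big(\alpha^2\dot\alpha+\tfrac13\dot\alpha^3\big)=(\alpha^2+\dot\alpha^2)N-2\alpha^3 .$$
The first gives $\dot\alpha^4\preceq C(\alpha^4+\alpha^2N^2)\preceq C\delta Q$. The second then gives
$$-2\alpha^3\preceq\delta^{-1/2}(\alpha^4+\dot\alpha^4)+\delta^{1/2}N^2\preceq C\sqrt\delta\,Q,$$
which is (5.7).

Subtracting (5.10) from (5.2) gives $\ddot h=\tilde\Delta v+O(|h|+|h|^3+G)+\mathcal R$. Multiplying by $h$, we get
$$|\dot h|^2\equiv\tilde\nabla h\cdot\tilde\nabla v+O(Q_0)=O(Q_0).$$
By (5.9), $Q\le-2\mathcal N+C(Q_0+|\dot h|^2)+C\sqrt\delta\,Q$. For small $\delta$, these two relations give (5.8). ∎

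### 5.3. The wave field

Let $k=j-j_b$.

**Lemma 5.3.** *There is a function $\psi$ on $[s_0,s_1]\times\mathbb H$, equal to $\varphi+z\times h$ on $\{d\ge2r\}$, with*
$$\|\psi\|_{H^1}+\|\psi_s\|_2\lesssim1,\qquad\|\hat d^{\,4}\nabla\psi\|_2+\|\hat d^{\,4}\psi_s\|_2\lesssim\mathcal D^{1/2}+\omega.\tag{5.11}$$
*The remainders $\kappa=k-\nabla\psi$ and $\kappa_0=q-\psi_s-\Theta_s$ satisfy*
$$\|(\kappa,\kappa_0)\|_{L^1(d<2r)}\lesssim r,\qquad\|(\kappa,\kappa_0)\|_{L^1\cap L^{4/3}(d>2r)}\le\varepsilon^{1/4}.\tag{5.12}$$
*Moreover,*
$$\|\psi\|_{H^{-2}}+\|q\|_{H^{-3}}\lesssim_R\omega,\qquad\|\psi\|_2\lesssim_R\omega^{1/3},\tag{5.13}$$
$$\|\hat d^{\,3}\psi\|_2\lesssim_R\mathcal D^{1/4}\omega^{1/3}+\omega^{2/3}.\tag{5.14}$$

*Proof.* Let $\psi_0=\varphi+z\times h$ on $\{d\ge r\}$. Then $|\tilde\nabla\psi_0|^2+\dot\psi_0^2\lesssim Q$. Let $m_l(s)$ be the mean of $\psi_0$ on the annulus $r<\operatorname{dist}(y,b_l)<2r$, weighted by a fixed bump function of $d/r$. In $D(b_l,2r)$ set
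$$\psi=m_l+\chi_1(d/r)(\psi_0-m_l).$$
On the annulus, Poincaré's inequality gives $\|\psi_0-m_l\|_2\lesssim r$. The $s$ derivative of the normalized weight is $O(r^{-3})$ and has integral zero, so $|m_l'|\lesssim r^{-1}$. Now (5.11) follows from Lemma 5.1 and $-\Delta\ge\frac14$.

The first bound in (5.12) follows from (2.3), (3.4) and (5.11). On $\{d>2r\}$, a direct computation gives
$$\kappa=M\times\nabla(v+z)+2wj_b,\qquad\kappa_0=M\times(v+z)_s+2w\Theta_s .$$
There $\|M\|_2+\|w\|_2\lesssim\varepsilon$ and $\|M\|_4\lesssim\varepsilon^{1/2}$, which proves the second bound.

By conservation of charge,
$$\psi_s=q-\Theta_s-\kappa_0,\qquad q_s+q=\Delta\psi+\operatorname{div}\kappa .$$
Since $-\Delta\ge\frac14$, the spectral theorem shows that the homogeneous system decays like $e^{-s/3}$ in $H^{-2}\times H^{-3}$. By (2.3), (4.5) and (5.12), the sources are $O_R(\omega)$ in this space.

At $s=s_0$ we use $\Delta\psi=\operatorname{div}(j-j_a-\kappa)$ and (3.5). They show that the data have norm $O(\eta+1/s_0)$. Duhamel's formula proves the first part of (5.13), and interpolation with $H^1$ proves the second.

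For (5.14), choose a smooth positive weight $\sigma$ off the points $b_l$, equal to $d^4$ for $d\le R$ and to one for $d\ge2R$. Let $X=\|\hat d^{\,3}\psi\|_2$. By Hölder's inequality, interpolation and (5.11),
$$X\lesssim_R\|\sigma\psi\|_2^{3/4}\|\psi\|_2^{1/4}\lesssim_R\|\sigma\psi\|_{H^1}^{1/2}\,\omega^{1/3}\lesssim_R(\mathcal D^{1/2}+X+\omega)^{1/2}\omega^{1/3}.$$
Young's inequality gives (5.14). ∎

## 6. Improved energy estimate

Substituting $u=u_bv$, we have the exact decomposition
$$T=T_b+T^{\rm lin}+T^{\rm quad}-2wT_b,$$
where
$$T^{\rm lin}=j_b\otimes k+k\otimes j_b-(j_b\cdot k)g,$$
$$T^{\rm quad}=\nabla v\otimes\nabla v-\big(\tfrac12|\nabla v|^2-\tfrac12|u_s|^2+V\big)g .$$
We test each part against $B$ and $A_l$. The part $2wT_b$ contributes $O_R(\varepsilon)$.

### 6.1. The homogeneous part

**Lemma 6.1.** *We have $\int B:T_b=-\pi n$ and $\int A_l:T_b=-\nabla_{b_l}W$.*

*Proof.* Let $\mathbf n=\nabla d$. Since $T_b$ is trace free and divergence free, the integrals are the limits as $\tau\to0$ of
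$$\oint_{d=\tau}T_b(\nabla F,\mathbf n)\qquad\text{and}\qquad-\oint_{d=\tau}T_b(\nabla\xi_l,\mathbf n).$$
In the first, $\nabla F=(\tau+O(\tau^3))\mathbf n$ and $T_b(\mathbf n,\mathbf n)=-\frac12\tau^{-2}+O(\tau^{-1})$. Each circle contributes $-\pi$.

In the second, write $j_b=\nabla\theta_l+\nabla H_l$. The part quadratic in $\nabla\theta_l$ is a multiple of $(\cos\theta_l,\sin\theta_l)$ and integrates to zero. The part quadratic in $\nabla H_l$ is $O(\tau)$. For the component along a unit vector $\mathbf e$, the mixed part tends to
$$-\int_0^{2\pi}(\mathbf n^\perp\!\cdot\mathbf e)(\mathbf n\cdot\nabla H_l)-(\mathbf n^\perp\!\cdot\nabla H_l)(\mathbf n\cdot\mathbf e)\,d\theta_l=-2\pi\,\mathbf e\cdot\nabla^\perp H_l(b_l).$$
Now use (2.4). ∎

### 6.2. The linear part

Let $Y=|\mu|+|\nabla W(b)|$.

**Lemma 6.2.** *We have $\int A_l:T^{\rm lin}=O_R(\omega)$ and*
$$\int B:T^{\rm lin}=\frac d{ds}O_R(\omega)+O\Big(\frac{R^{1/2}Y}s\Big)+O_R(\omega^2).$$

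*Proof.* For a symmetric tensor $A$ we have $A:T^{\rm lin}=Z\cdot k$, where $Z=(2A-g\operatorname{tr}A)j_b$. For $A=A_l$ or $A=B$, the field $Z$ is supported in $\{d\le R\}$, has $C^3$ norm $O_R(1)$, and is $O_R(d^6)$. By (5.12),
$$\int Z\cdot k=-\int\psi\operatorname{div}Z+O_R(\omega^2).$$
The first claim follows from (5.13).

For $A=B$, put $P=\nabla F\cdot j_b$. Since $\Theta$ is harmonic, Bochner's formula gives
$$\Delta P=\operatorname{div}\big((2\nabla^2F-g\Delta F)j_b\big)=-\operatorname{div}Z .$$
In $D(b_l,R)$ we have $P=\nabla F\cdot\nabla H_l$. So $P$ is smooth in $(y,b)$, is supported in $\{d\le R\}$, and satisfies $|P|\lesssim d$. By (2.4), $|\nabla P|\le C|\nabla W|+C_Rd$.

Using $\operatorname{div}k=q_s+q$ and $q=\psi_s+\Theta_s+\kappa_0$, we get
$$\int\psi\Delta P=\frac d{ds}\int P(q+\psi)-\int P_s(q+\psi)+\int P(\Theta_s+\kappa_0)+\int\nabla P\cdot\kappa .$$
By (4.5) and (5.13), the first two integrals on the right are $O_R(\omega)$ and $O_R(\omega^2)$. By (2.3) and (5.12), the third is $O(R^2|b'|)+O_R(\omega^2)$ and the fourth is $O(r|\nabla W|)+O_R(\omega^2)$. ∎

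### 6.3. The quadratic part

**Lemma 6.3.** *We have*
$$\int A_l:T^{\rm quad}=\frac d{ds}O(\varepsilon^{1/4})+O_R(\mathcal D^{1/2}+\omega),\tag{6.1}$$
$$\int B:T^{\rm quad}\ge c\,\mathcal D+\frac d{ds}O_R(\omega^{1/3})-C_R\,\omega^{4/3}.\tag{6.2}$$

*Proof.* Let $A$ be $A_l$ or $B$, and let $\zeta=\chi_1(d/2r)\operatorname{tr}A$. The region $\{d<4r\}$ contributes $O_R(r^7s)$. On $\{d>2r\}$,
$$|u_s|^2-|v_s|^2=2\Theta_sq-|u|^2\Theta_s^2 .$$
By (5.11) and (5.12), the integral of this against $\zeta$ is $O_R(\omega\mathcal D^{1/2}+\omega^2)$. Therefore
$$\int A:T^{\rm quad}=\int A(\nabla v,\nabla v)-\frac12\int\zeta\mathcal L\,dA+O_R(\omega\mathcal D^{1/2}+\omega^2).\tag{6.3}$$

By Lemma 5.1, (5.4) and the Cauchy–Schwarz inequality,
$$\int_{d>r}\hat d^{\,7}(Q+|\alpha|^3)\,dA\lesssim\mathcal D^{1/2}+\omega .$$
Since $\mathcal L\equiv-\alpha^3+O(Q)$, this and (5.5) prove (6.1).

For $A=B$ we have $\zeta=\beta$. We first estimate the integral of $\mathcal N$. We have $v\times\nabla v=k-2wj_b$ and $v\times v_s=q-(1+2w)\Theta_s$. Multiplying $q_s+q=\operatorname{div}k$ by $\beta\varphi$ gives
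$$\int\beta\mathcal N\,dA=-\frac d{ds}\int\beta\varphi q+\int(\beta_s-\beta)\varphi q-\int\varphi\,\nabla\beta\cdot k+\int\beta\varphi_s\Theta_s+O(\varepsilon^{1/4}).$$
On $\{d>2r\}$ we have $\|\varphi\|_4\lesssim1$ and $\|\varphi-\psi\|_2\lesssim\varepsilon$. So by (5.12), in the first three integrals we may replace $(\varphi,q,k)$ by $(\psi,\psi_s+\Theta_s,\nabla\psi)$, with errors $O_R(\varepsilon^{1/4})$.

Also $|\beta|+|\beta_s|+|\nabla\beta|\lesssim_R\hat d^{\,7}$. Lemma 5.3 now gives
$$\int\beta\mathcal N\,dA=\frac d{ds}O_R(\omega^{1/3})+O_R\Big((\mathcal D^{1/4}\omega^{1/3}+\omega^{2/3})(\mathcal D^{1/2}+\omega)\Big).\tag{6.4}$$

Up to terms as in (5.5), Lemmas 5.1 and 5.2 give
$$\int B(\nabla v,\nabla v)\ge c_1\Big(\mathcal D+4\int\beta\mathcal N\,dA\Big),\qquad\int\beta\mathcal L\,dA\le\int\beta\mathcal N\,dA+C\sqrt\delta\,\mathcal D .$$
Here $c_1>0$ and $C$ do not depend on $\delta$ or $R$. Insert these bounds and (6.4) in (6.3), take $\delta$ small, and apply Young's inequality. This proves (6.2). ∎

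### 6.4. Proof of Theorem 1.1

Put $f=\mu+\nabla W(b)=\pi sb'+\nabla W(b)$. By (4.4), (4.5) and the last three lemmas,
$$\frac d{ds}\big(f+O(\varepsilon^{1/4})\big)+f=O_R(\mathcal D^{1/2}+\omega^{1/2}).\tag{6.5}$$

By (2.2), $\frac d{ds}I(s,b(s))=-\int B:T-b'\cdot\mu$. Moreover,
$$-b'\cdot\mu-b'\cdot\nabla W=-\frac{(f-\nabla W)\cdot f}{\pi s}\le\frac{C|f|}s .$$
The same lemmas therefore give
$$\frac d{ds}\Big(I-\pi ns-W(b)+O_R(\omega^{1/3})\Big)+c\,\mathcal D\le\frac{C|f|+CR^{1/2}Y}s+C_R\,\omega^{4/3}.\tag{6.6}$$

We add to (4.3) the bootstrap assumption
$$\int_{s_0}^{s_1}\mathcal D\,ds\le1.\tag{6.7}$$

*The error in the motion law.* We have $|f(s_0)|\lesssim1+\eta\sqrt{s_0}$. Solving (6.5) and using Young's convolution inequality, we get
$$|f|\le C\eta\sqrt{s_0}\,e^{-(s-s_0)}+C_R(s^{-1/2}+f_*),\qquad\|f_*\|_{L^2(s_0,s_1)}\le1 .$$
Hence
$$\mathcal T(s):=\int_s^{s_1}\frac{|f(\sigma)|^2}{2\pi\sigma}\,d\sigma\le C\eta^2e^{-2(s-s_0)}+\frac{C_R}s,$$
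and
$$\mathcal T(s_0)+\int_{s_0}^{s_1}\big(|f|+\mathcal T^{1/2}\big)\frac{ds}s=o(1).\tag{6.8}$$

*The length of the curve.* The function $\mathcal H=W(b)+\mathcal T$ satisfies
$$\mathcal H'=-\frac{|\mu|^2+|\nabla W|^2}{2\pi s}\le-\frac{Y^2}{4\pi s}.$$
In particular,
$$W(b(s))\le W(a(s_0))+o(1).\tag{6.9}$$

The Łojasiewicz inequality [Ło] states that near a critical point $b^*$ of an analytic function, $|W-W(b^*)|^\vartheta\le C|\nabla W|$ for some $\vartheta\in[\frac12,1)$. By compactness, the set $\mathcal C$ of critical values on $\{W\le K+1\}$ is finite. It is nonempty, since $W$ has a minimum. On this sublevel set we get, with a single exponent $\vartheta$,
$$\operatorname{dist}(W,\mathcal C)^\vartheta\lesssim|\nabla W| .$$

At times when $Y>\mathcal T^{1/2}$, it follows that $\operatorname{dist}(\mathcal H,\mathcal C)^\vartheta\lesssim Y$. Thus
$$Y/s\lesssim-\mathcal H'\operatorname{dist}(\mathcal H,\mathcal C)^{-\vartheta}$$
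at those times. At the other times we use (6.8). Since $\mathcal H$ is monotone,
$$\int_{s_0}^{s_1}Y\,\frac{ds}s\lesssim\int_{\min W}^{K+2}\operatorname{dist}(\tau,\mathcal C)^{-\vartheta}\,d\tau+o(1)\lesssim1.\tag{6.10}$$
This bound does not depend on $R$.

*Closing the bootstrap.* By (4.6), $\mathcal E=I-\pi ns-n\gamma-W(b)+O(R)$. Integrate (6.6), using (6.8), (6.10) and $\int_{s_0}^\infty\omega^{4/3}ds=o(1)$. We obtain
$$\mathcal E(s)+c\int_{s_0}^s\mathcal D\le\delta_0+CR^{1/2}+o(1).\tag{6.11}$$
Also $\mathcal E\ge-o(1)$ by (3.2).

Choose $R$ small in terms of $\delta$, and then $\delta_0$ and $1/s_*$ small. Then (4.6), (6.9) and (6.11) strictly improve every inequality in (4.3) and (6.7). The curve $b$ stays in a compact subset of $\mathcal M$, so the solution of (4.2) continues. Hence all estimates hold on $[s_0,\infty)$.

Statement 1 follows from (4.6), (6.9) and (6.11), and statement 2 from (6.8).

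By (6.10), the curve $b$ has finite length, so $b$ and $a$ converge to some $a^\infty\in\mathcal M$. Since $\int^\infty|\nabla W(b)|\,ds/s<\infty$, the limit is a critical point. Finally, (5.13) gives
$$\|u-u_b\|_2\le\|\varphi\|_{L^2(d>2r)}+\|M\|_{L^2(d>2r)}+Cr\lesssim_R\omega^{1/3}.$$
By dominated convergence, $\|u_{b(s)}-u_{a^\infty}\|_2\to0$. This proves statement 3. ∎

## 7. Initial data and terminal velocities

### 7.1. Proof of Proposition 1.2

We prescribe data on $\{s=s_0\}$, starting from $(u_b,0)$. Let $\tau=1/s_0$.

In the Euclidean annulus $\tau<|y-b_l|<2\tau$, interpolate the smooth function $\Theta_b-\arg(y-b_l)$ to its value at $b_l$. This changes the energy by $O(\tau)$. In $|y-b_l|<\tau$, insert a rescaled and rotated almost minimizer from the definition of $\gamma$. We take its parameter to be $\varepsilon/(\tau\max\lambda)$, with the maximum over that disc. The resulting map can be taken smooth, with $|u|\le1$.

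Near infinity, $U_n-u_b\in H^1$ and $\partial_sU_n\in L^2$. We can therefore join the data to $(U_n,\partial_sU_n)$ on a distant annulus, at an arbitrarily small cost in energy.

The computation in Lemma 3.1 gives
$$E(s_0)\le n(\pi s_0+\gamma)+W(b)+o(1)\qquad\text{as }s_0\to\infty.$$
Also $j\to j_b$ in the Euclidean $L^1$ norm. Integrating by parts in (1.3), we get $a(s_0)\to b$. So (1.4) holds strictly for large $s_0$.

The data differ from those of $U_n$ only on a compact set $\Sigma_0$ of the hyperboloid. Extend a neighborhood of $\Sigma_0$ to a uniformly spacelike Cauchy surface that is flat near infinity, and use the data of $U_n$ on the rest of it. The defocusing cubic equation (1.1) has a global smooth solution with these data, by the standard energy argument.

This solution equals $U_n$ outside the causal future and past of $\Sigma_0$, and in particular on the rest of the hyperboloid. The future of $\Sigma_0$ lies in $\{t-|x|\ge c\}$ for some $c>0$. So the solution is admissible, with any $t_0>\max_{\Sigma_0}t$.

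A perturbation as in the statement affects only a fixed compact part of the hyperboloid. By the energy estimate for the difference of two solutions, it is small there in $H^1\times L^2$. Both $E(s_0)$ and $a(s_0)$ are continuous in that norm. ∎

### 7.2. Proof of Theorem 1.3

At a critical point $a$ we have $\frac d{d\tau}W(\tau a)|_{\tau=1}=0$, that is,
$$-n(n-1)+2\sum_{l,m}\frac{a_l\bar a_m}{1-a_l\bar a_m}+\sum_l\frac{2|a_l|^2}{1-|a_l|^2}=0 .$$
The last sum is $\sum_l(\Gamma(a_l)-1)$. Expanding the geometric series gives (1.5). For $n=1$, this forces $a=0$.

Let $n=2$. If $a_1,a_2\ne0$, both $|a_1-a_2|^2$ and $|1-a_1\bar a_2|^2$ are affine functions, with negative slope, of the cosine of the angle between $a_1$ and $a_2$. So at a critical point the two points lie on a line through the origin.

Let $x_1>x_2$ be their signed hyperbolic distances from the origin. After a rotation, $a_l=\tanh(x_l/2)$, and
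$$\frac W{2\pi}=-\log\sinh(x_1-x_2)+4\log\cosh\frac{x_1}2+4\log\cosh\frac{x_2}2+\text{const}.$$
The critical point equations are
$$\coth(x_1-x_2)=2\tanh(x_1/2)=-2\tanh(x_2/2).$$
So $x_2=-x_1$. With $\Gamma=\cosh x_1$, the remaining equation is $2\Gamma^2-4\Gamma+1=0$. Its only root with $\Gamma\ge1$ is $1+1/\sqrt2$.

For the last claim, apply Theorem 1.1 with $K=W(a^*)+1$ and $s_0=s_k$, for large $k$. Then $a(s)$ converges to a critical point, which must be $a^*$. The critical set has measure zero because $W$ is analytic and nonconstant on the connected manifold $\mathcal M$. ∎
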